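\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Spontaneous stochasticity in shell models]{Spontaneous stochasticity in the GOY and SABRA shell models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the GOY and SABRA shell models are spontaneously stochastic, for every shell ratio and all coefficients of the three-dimensional regime. The equation is driven by a fractional Brownian motion with any Hurst parameter $H\in(0,1)$, whose amplitude vanishes with the viscosity. The initial condition is fixed and deterministic. It belongs to $H^s$ for every $s<1$, and the result is false in $H^1$. First, we show that an error passes from one unstable scale to the next larger one through a resonance which the turbulent small scales cannot cancel. Then, by induction over the scales, we prove that every inviscid limit is a random solution of the deterministic equation. The time at which a given scale becomes unpredictable is finite and, to leading order, independent of the noise.
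\end{abstract}

\maketitle

\section{Introduction}

This paper is about what remains of a small noise in a shell model of turbulence when the noise and the viscosity are removed together. The unknowns are complex amplitudes $u_n$, attached to wavenumbers $k_n=\lambda^n$ with $\lambda>1$. They solve
\begin{equation}\label{SHELL}
du_n+\nu k_n^2u_n\,dt=B_n(u,u)\,dt+\sigma_n\,d\zeta_n,\qquad n\ge1,
\end{equation}
with $u_{-1}=u_0=0$. Here $\nu>0$ is the viscosity and the $\zeta_n$ are independent complex fractional Brownian motions. After a constant change of phase, the nonlinearity is
\[
B_n(u,u)=ak_{n+1}\bar u_{n+1}\bar u_{n+2}+bk_n\bar u_{n-1}\bar u_{n+1}+ck_{n-1}\bar u_{n-1}\bar u_{n-2}
\]
for the GOY model \cite{G,goy}, and
\[
B_n(u,u)=ak_{n+1}\bar u_{n+1}u_{n+2}+bk_n\bar u_{n-1}u_{n+1}+ck_{n-1}u_{n-1}u_{n-2}
\]
for the SABRA model \cite{sabra}. We assume throughout that the real coefficients are in the three-dimensional regime,
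\begin{equation}\label{3D}
a+b+c=0,\qquad -1<c/a<0 .
\end{equation}

For fixed $\nu>0$ these models are well posed, see \cite{clt} without noise and \cite{Barsanti} with white noise. Bessaih, Garrido-Atienza and Schmalfu{\ss} \cite{BGS} constructed unique pathwise solutions for a multiplicative fractional noise. At fixed viscosity, a noise of vanishing amplitude leaves no trace on a bounded time interval. Lorenz \cite{Lorenz} predicted that turbulence is different. An error at a very small scale should contaminate the next larger scale within one turnover time, and these times are summable. The large scales should then become unpredictable after a finite time, however small the initial error. See also Ruelle \cite{Ruelle} on the role of thermal fluctuations. In present terminology, the joint limit of vanishing viscosity and noise should be \emph{spontaneously stochastic}: it should be a random process, although both the limit equation and the initial condition are deterministic.

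\smallskip

We prove this for \eqref{SHELL}. We give an explicit steady state $U$ of the inviscid model, with $|U_n|\le Cn^2/k_n$, and start \eqref{SHELL} from $U$. The noise is of the size of a power of $\nu$. It may act on all shells up to a cutoff, or only on shells which recede to infinity as $\nu\to0$. Theorem \ref{t1} shows that the error reaches the $m$-th of a fixed sequence of scales at time $T_0/m+O(m^{-2})$, where $T_0$ does not depend on the noise. Theorem \ref{t2} shows that every limit law is non-deterministic on every interval $[0,t]$. It gives no mass to the steady solution, which is the one selected by viscosity alone. The regularity of $U$ is optimal on the Sobolev scale, because the limit is deterministic for a positive time when the initial condition is in $H^1$.

The state $U$ consists of a sequence of unstable peaks joined by weak ramps. The noise alone would need a time of order $\log(1/\nu)$ to destabilize a given peak, so the error has to be handed down from peak to peak. The difficulty is that, once the instability of a peak has saturated, we know nothing about the scales beyond it except a bound on their energy. The signal which they send after saturation could cancel the signal sent before. We make the growth rates of consecutive peaks differ by a relative amount of order $1/m$. The signal sent during the linear phase is then almost resonant with the next peak and gains a factor $m$, whereas the later signal does not. This gain is only useful if the attenuation along a ramp, which is of order $e^{-Cm^6}$, is computed up to a bounded factor. That computation is the technical core of the proof.

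\smallskip

Spontaneous stochasticity is well understood for non-Lipschitz ordinary differential equations \cite{BB} and for particles in the Kraichnan flow \cite{BGK,LR}. For the velocity itself there is strong numerical evidence, in shell models \cite{M16,BMEG,Val} and for vortex sheets \cite{TBM}. The setting of Bandak, Mailybaev, Eyink and Goldenfeld \cite{BMEG}, a singular steady state of the SABRA model perturbed by a vanishing noise, is the closest to ours. The closest rigorous results known to us are those of Mailybaev and Raibekas \cite{MR1,MR2}, for multiscale systems in discrete time built for this purpose. We know of no earlier proof for the GOY or SABRA model. For their inviscid versions, local well-posedness in $H^1$ is proved in \cite{clt2}, and finite-time blow-up was recently proved by Kim \cite{Kim} with computer assistance. Deterministic non-uniqueness for dyadic models is shown in \cite{FK,P24}. The idea of a chain of instabilities in which each scale triggers the next is used in \cite{P24,P26}. Our resonance is a discrete version of the dominance of the leading edge in a front invading an unstable state \cite{vS}. The passage from linear to nonlinear growth follows the scheme of \cite{GS}.

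\smallskip

The result has limits. Our initial condition is a special one. We do not treat smooth data after blow-up, nor the Kolmogorov state used in \cite{BMEG}. We describe all limit laws, but we do not prove that there is only one.

\smallskip

Section 2 contains the functional setting and a linear instability. In Section 3 we introduce the initial condition and the noise. Section 4 defines spontaneous stochasticity and excludes it for regular data. In Section 5 we estimate the transfer of an error from one peak to the next, and in Section 6 we prove the two theorems. Section 7 treats the standard parameters as an example. Section 8 contains the proof of the resonance lemma.

\smallskip

The letters $C$ and $c_0$ stand for large and small positive constants whose values may vary. They never depend on $\nu$ or on the index $m$ of a peak.

\section{Preliminaries}

\subsection{Spaces and operators}
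Let $V=\ell^2(\CC)$, regarded as a real Hilbert space with norm $\|\cdot\|$. Let $Au=(k_n^2u_n)$ and $V_\alpha=D(A^\alpha)$, so that $V_{s/2}$ plays the role of $H^s$. In both models $B(u,u)$ is the diagonal of a real bilinear map with
\begin{equation}\label{B}
(B(u,v),v)=0,\qquad \|B(u,v)\|\le C\|u\|\sup_nk_n|v_n|,
\end{equation}
see \cite{clt,BGS}. The same is true for the model in which all shells below a given one are set to zero.

\subsection{Every third shell}
We call the shells with $3\mid n$ the \emph{background}, and the other shells the \emph{chain}. Any three consecutive shells contain exactly one background shell. This has three consequences.
\begin{itemize}
\item A sequence supported on the background satisfies $B(u,u)=0$.
\item For a background shell, $B_n(u,u)$ is a quadratic form in the four nearest chain shells.
\item For a chain shell, $B_n(u,u)$ is real-linear in its two neighbours on the chain. The coefficients are linear in the adjacent background shells.
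\end{itemize}
In particular both models commute with the map $\cS$ which changes the sign of all chain shells.

If the background is real, the real and imaginary parts of the chain decouple. We call them the \emph{channels} $+$ and $-$. For the real parts $x_j$ of $u_{3j+1}$ and $y_j$ of $u_{3j+2}$, the inviscid equations are
\begin{equation}\label{chain}
\begin{split}
\dot x_j&=k_{3j+1}(a\lambda u_{3j+3}+bu_{3j})\,y_j+ck_{3j}u_{3j}\,y_{j-1},\\
\dot y_j&=ak_{3j+3}u_{3j+3}\,x_{j+1}+k_{3j+1}(b\lambda u_{3j+3}+cu_{3j})\,x_j .
\end{split}
\end{equation}
For the imaginary parts, the right-hand sides change sign in the GOY model. In the SABRA model, $\lambda$ is replaced by $-\lambda$ inside the two brackets. The first coefficient in each line carries information to larger scales, and we call it a \emph{downward coupling}.

\subsection{An unstable profile}
For $\eta\in(0,1)$ put
\[
\rho_0=1,\qquad \rho_d=(-1)^{d(d-1)/2}\,\eta/d\quad(d\ge1).
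\]
Let $\cH$ be the $\ell^2$ space over the integers $n\le2$ with $3\nmid n$. Let $\cL=\cL^+\oplus\cL^-$ be the bounded operator on $\cH$ defined by the chain equations with background $u_{-3d}=\rho_d$ for $d\ge0$ and $u_3=0$.

\begin{lemma}\label{l1}
If $\eta$ is small, there are $\kappa>\kappa_1>0$ and a projection $\Pi$ such that
\[
\|e^{t\cL}-e^{\kappa t}\Pi\|\le Ce^{\kappa_1t},\qquad t\ge0 .
\]
The range of $\Pi$ is spanned by one eigenvector in each of one or two channels, which we call dominant. In a dominant channel, $\Pi$ does not annihilate the basis vector of the shell $n=2$, and the eigenvector is non-zero at every sufficiently low shell.
\end{lemma}

\begin{proof}
For $\eta=0$ the operator $\cL^\pm$ acts only on the shells $-2,-1,1,2$. In both channels it is tridiagonal with zero diagonal, and the products of opposite entries are $ab\lambda^{-2}$, $ac$ and $bc\lambda^2$. Its characteristic polynomial is
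\begin{equation}\label{char}
z^4-(ab\lambda^{-2}+ac+bc\lambda^2)z^2+ab^2c .
\end{equation}
By \eqref{3D} the constant term is negative. So the roots are $\pm\kappa_0$, with $\kappa_0>0$, and two imaginary numbers. The operator changes by $O(\eta)$ in norm. For small $\eta$, each $\cL^\pm$ therefore has a simple real eigenvalue $\kappa^\pm>3\kappa_0/4$, and the rest of its spectrum lies in $\Re z<\kappa_0/2$. We take $\kappa=\max\kappa^\pm$ and let $\Pi$ be its spectral projection.

No downward coupling vanishes, since $0<|b|<|a|$ and $|\rho_{d+1}|\le|\rho_d|$. Hence a left eigenvector which vanishes at the top shell vanishes at the next one, and so on. Suppose that a right eigenvector vanishes at a shell so low that the part of $\cL$ below it has norm less than $\kappa$. Then it vanishes below this shell. By the downward couplings it also vanishes above it.
\end{proof}

We fix such an $\eta$. It depends only on $a$, $b$ and $\lambda$.

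\section{The initial condition and the noise}

Put $n_0=0$ and $n_m=n_{m-1}+3m^3$, and let $\alpha_m=m^8/k_{n_m}$. The initial condition is
\begin{equation}\label{U}
U_{n_m-3d}=\alpha_m\rho_d\qquad(m\ge1,\ 0\le d<m^3),
\end{equation}
with $U_n=0$ on the chain. We call $n_m$ the $m$-th \emph{peak}, and the shells between $n_{m-1}$ and $n_m$ its \emph{ramp}. Since $n_m\sim\frac34m^4$, we have $k_n|U_n|\le Cn^2$. So $U\in V_\alpha$ for all $\alpha<1/2$. Moreover $B(U,U)=0$.

The $\zeta_n$ are independent, and their real and imaginary parts are independent fractional Brownian motions with Hurst parameter $H\in(0,1)$. The case $H=1/2$ is white noise.

\smallskip

{\bf Assumption (N)} Fix $K\ge0$, $\beta\in(0,1/2)$ and $\gamma>\beta(K+1)$. Let $N$ be the largest integer with $k_N\le\nu^{-\beta}$. Let $j=j(\nu)\ge0$ be any integer with $n_j+2\le N$. Then
\[
\sigma_n=\nu^\gamma k_n^K\quad\text{for }n_j<n\le N,\qquad \sigma_n=0\quad\text{otherwise}.
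\]

For $j=0$ all shells up to the cutoff are forced. For the largest admissible $j$, only wavenumbers $k_n\ge\nu^{-\beta+o(1)}$ are forced.

Let $\varpi_n(t)=\sigma_n\int_0^te^{-\nu k_n^2(t-s)}d\zeta_n(s)$, defined by integration by parts. Then $v=u-\varpi$ solves $\dot v+\nu Av=B(u,u)$. As in \cite{clt,BGS}, Galerkin approximation gives for every path a unique solution $u^\nu\in C([0,1],V)\cap L^2(0,1,V_{1/2})$, and $v$ satisfies the energy equality.

We use the notation
\[
L=\log(1/\nu),\qquad M=\max\{j,\lceil L^{1/5}\rceil\},\qquad \mu_m=\kappa m^8 .
\]
For small $\nu$ we have $n_M+2\le N\le CL$, and so $M^4\le CL$. The event
\[
\cA=\Big\{\sup_{[0,1]}|\zeta_n|\le L\ \text{ for all }n\le N\Big\}
\]
has probability at least $1-C/L$. On $\cA$ we have $|\varpi_n|\le2\sigma_nL$. Hence, for $m\le M$,
\begin{equation}\label{small}
\sum_nk_n|\varpi_n(t)|+\nu k_{n_{m+1}+2}^2\le\nu^{c_0}\le e^{-c_0m^4}.
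\end{equation}

Consider a vector indexed by the chain shells $n\le n_m+2$. We shift its part on $n>n_{m-1}+2$ by $-n_m$ and extend it by zero to an element of $\cH$. The lower part is kept as a second component, on which we let $\Pi$ be zero. The Euclidean norm is denoted by $|\cdot|$. Let $\omega^m$ be the vector $(\sigma_n\zeta_n/\alpha_m)$ of this kind, and put
\[
\varsigma_m=\sigma_{n_m+2}/\alpha_m,\qquad g_m=\int_0^1e^{-\mu_ms}\,\Pi\,d\omega^m(s).
\]
If $m<j$, then $\varsigma_m=0$ and no shell up to $n_{m+1}$ is forced. If $j\le m\le M$, we call the peak \emph{forced}, and
\begin{equation}\label{sig}
\log\varsigma_m=-\gamma L+O(m^4),\qquad c_0\nu^\gamma\le\varsigma_m\le L^{-2}e^{-c_0m^4}.
\end{equation}
On $\cA$ we have $|\omega^m|\le\varsigma_mL^2$ and $|g_m|\le C\varsigma_mL^2$.

\begin{lemma}\label{l2}
The $g_m$ are independent centered Gaussian vectors. For a forced peak with $m$ large, any vector $z$, and $0<r\le|z|/2$,
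\[
\PP(|g_m+z|\le\varsigma_mL^{-3})\le C/L,\qquad \PP(|g_m+z|\le r)\le Cr/|z| .
\]
The first bound also holds for $z=0$.
\end{lemma}

\begin{proof}
Different $g_m$ depend on disjoint sets of shells. By self-similarity, $\int_0^1e^{-\mu s}d\Re\zeta_n$ has standard deviation at least $c_0\mu^{-H}$ for large $\mu$. By Lemma \ref{l1}, the shell $n_m+2$ then gives some coordinate of $g_m$ a standard deviation of at least $c_0\varsigma_m/\mu_m$. Since $\mu_m\le CL^2$, the first bound follows. For the second, project on the direction of $z$. A centered Gaussian density on the line is at most $C/|z|$ at distance $|z|/2$ or more from the origin.
\end{proof}

\section{Definition of spontaneous stochasticity}

We give $\CC^\NN$ the product topology and consider the laws of $u^\nu$ on $C([0,1],\CC^\NN)$, for an initial condition $u(0)\in V$ which does not depend on $\nu$.

\begin{definition}
A \emph{limit law} is a weak limit of the laws of $u^\nu$ along a sequence $\nu\to0$. The model is \emph{spontaneously stochastic} at $u(0)$ if, for every limit law and every $t\in(0,1]$, the restriction of this law to $[0,t]$ is not a Dirac mass.
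\end{definition}

\begin{prop}\label{p1}
Assume {\bf (N)}. Every sequence $\nu\to0$ has a subsequence along which the laws converge. Every limit law is carried by solutions of
\begin{equation}\label{euler}
\dot u_n=B_n(u,u),\qquad \|u(t)\|\le\|u(0)\|,
\end{equation}
with the given initial condition. If $u(0)\in V_{1/2}$, there is $T>0$ such that $u^\nu$ converges in probability in $C([0,T],V)$ to a deterministic limit.
\end{prop}

\begin{proof}
By \eqref{B} and \eqref{small}, on $\cA$ the function $v=u^\nu-\varpi$ satisfies $\frac d{dt}\|v\|\le C\nu^{c_0}(\|v\|+1)$. Hence $\|u^\nu(t)\|\le\|u(0)\|+o(1)$, and each $v_n$ is Lipschitz uniformly in $\nu$. This gives tightness. Each equation involves finitely many shells, so it passes to the limit.

If $u(0)\in V_{1/2}$, then \eqref{euler} has a solution $u^0\in C([0,T],V_{1/2})$ for some $T>0$, by \cite[Theorem 4]{clt2}. For $w=v-u^0$ we have
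\[
\dot w+\nu Aw=-\nu Au^0+B(u^\nu,w)+B(u^\nu,\varpi)+B(w+\varpi,u^0).
\]
By \eqref{B}, $\frac d{dt}\|w\|^2\le C\|w\|^2+C\nu^{c_0}$ on $\cA$, and Gronwall's lemma applies.
\end{proof}

\section{Transfer of an error from one peak to the next}\label{s5}

From now on $u=u^\nu$ starts from $U$. This section is deterministic. We fix a path in $\cA$ and an index $m_0\le m\le M$, and all times lie in $[0,1]$. The constant $m_0$ is taken so large that the inequalities below which hold for large $m$ are valid. We write
\[
\mu=\mu_m,\qquad p=(m+1)^3,\qquad \Delta_m=\mu_m-\mu_{m-1},
\]
so that $7/m\le\Delta_m/\mu_m\le8/m$. Let $X=X^m$ be the vector $(u_n/\alpha_m)$, indexed by the chain shells $n\le n_m+2$. It vanishes at $t=0$. Put
\[
\bar X(t)=\sup_{s\le t}e^{\mu(t-s)/4}|X(s)| .
\]
This function is non-decreasing, and
\[
\mu\int_0^t|X|\,ds\le4\bar X(t),\qquad \mu\int_0^t|X|^2ds\le2\bar X(t)^2 .
\]
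A small constant $\delta>0$ will be fixed in Lemma \ref{l5}.

\begin{definition}\label{fire}
Let $Z\ne0$ be in the range of $\Pi$. Put $E(t)=|Z|e^{\mu_mt}$ and define $t_m$ by $E(t_m)=\delta$. The peak $m$ \emph{fires with seed} $Z$ if $m^2/\mu_m\le t_m\le1$ and
\begin{align}
|X^m(t)|&\le e^{(\mu_m-\Delta_m/2)(t-t_m)}&&\text{for }0\le t\le t_m,\label{F1}\\
|X^m(t)-e^{\mu_mt}Z|&\le E(t)\big(E(t)+e^{-m}\big)&&\text{for }t_m-m^2/\mu_m\le t\le t_m.\label{F2}
\end{align}
\end{definition}

If $m<M$, we assume in this section that the peak $m+1$ fires with seed $Z_{m+1}$, and that $t^*:=t_{m+1}\le1/2$. If $m=M$, we assume nothing and put $t^*=0$.

We start with the equation for $X$. Let $u^>$ be the part of $u$ on the shells $n\ge n_m+3$. Let $f$ be the vector supported at the shell $n_m+2$ whose value is $\alpha_m^{-1}$ times the term of $B_{n_m+2}(u,u)$ with coefficient $a$. This is the only term in which a higher chain shell acts on $X$.

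\begin{lemma}\label{l3}
As long as $\bar X\le1$, we have
\begin{equation}\label{en}
\|u^>\|\le C\alpha_m(\lambda^{-3p}+\bar X^2)
\end{equation}
and
\[
dX=(\LL X+f+\cR)\,dt+d\omega^m,\qquad |\cR|\le C\mu(\lambda^{-m^3}+\bar X^2)\bar X .
\]
Here $\LL$ is a constant operator with $\|\LL\|\le C\mu$ and
\begin{equation}\label{semi}
\|e^{t\LL}-e^{\mu t}\Pi\|\le Ce^{(\mu-\Delta_m)t}.
\end{equation}
\end{lemma}

\begin{proof}
The lower shells enter the equations for $u^>$ only through $u_{n_m+1}$ and $u_{n_m+2}$. By \eqref{B} and \eqref{small}, $v^>=u^>-\varpi^>$ satisfies
\[
\frac d{dt}\|v^>\|\le C\mu\alpha_m|X|^2+C(\mu|X|+1)(\|v^>\|+\|\varpi^>\|).
\]
Both $\|U^>\|$ and $\|\varpi^>\|$ are at most $C\alpha_m\lambda^{-3p}$. Gronwall's lemma gives \eqref{en}.

For a background shell $n\le n_m$, integrating its equation gives
\[
k_n|u_n-U_n|\le C\mu(e^{-c_0m^4}+\bar X^2).
\]
By \eqref{en}, $k_{n_m+3}|u_{n_m+3}|\le C\mu(\lambda^{-3p}+\bar X^2)$. So in the equation for $X$ we may drop the viscosity, and replace the background by $U$ cut off above $n_m$, at the cost of an error of the size allowed for $\cR$.

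Next take $\LL=m^8\cL\oplus\LL'$, where $\LL'$ is the chain operator on the shells $n\le n_{m-1}+2$ with background $U$ cut off above $n_{m-1}$. The couplings which this removes or adds lie at the foot of the $m$-th ramp. They are $O(\mu\lambda^{-3m^3})$, and also go into $\cR$.

Apply the same splitting at the foot of every lower ramp. It shows that a solution of $\dot\xi=\LL'\xi$, extended by zero, solves the equation generated by $\bigoplus_{i<m}i^8\cL$ up to an error $O(|\xi|)$. Indeed $i^8\lambda^{-3i^3}$ is bounded. Lemma \ref{l1} and Gronwall's lemma give $\|e^{t\LL'}\|\le Ce^{\mu_{m-1}t}$ for $t\le1$. Since $\kappa_1m^8\le\mu_{m-1}$, we obtain \eqref{semi}.
\end{proof}

We now follow the signal $f$ along the ramp of the peak $m+1$. Fix a large integer $d_0$. Number the chain shells downwards, so that site $0$ is the shell $n_{m+1}-3d_0+1$. Let site $\ell$ be the shell $n_m+4$. Then $\ell=2p+O(1)$, and site $\ell+1$ is the shell $n_m+2$. Let $k_{(i)}$ be the wavenumber of site $i$, and let $\chi_i$ be the value of $u/\alpha_{m+1}$ there. For $1\le i\le\ell$,
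\begin{equation}\label{ramp}
d\chi_i=(R_i\chi_{i-1}+R_i'\chi_{i+1}-\nu k_{(i)}^2\chi_i)\,dt+\text{noise},
\end{equation}
where $R_i(t)$ and $R_i'(t)$ are real-linear maps of $\CC$ determined by the background. With the same notation for the downward coupling into site $\ell+1$,
\[
f=\frac{\alpha_{m+1}}{\alpha_m}R_{\ell+1}\chi_\ell .
\]

Let $\tau$ be the first time at which $\bar X^2=\lambda^{-3p}$, or $\tau=1$ if there is none. For $t\le\tau$, \eqref{en} gives $\|u^>\|\le C\alpha_{m+1}$, with $C$ independent of $d_0$. We fix $d_0$ so large that the eigenvectors of Lemma \ref{l1} are non-zero at site $0$, and that for $t\le\tau$
\begin{equation}\label{R}
\|R_i\|+\|R_i'\|\le\tfrac1{20}\lambda^{-2K}(1-\lambda^{-3/2})\,\mu\,\lambda^{-3i/2}.
\end{equation}
Here and below $R'_{\ell+1}$ is understood to be zero.

When the background equals $U$, the maps $R_i$ and $R_i'$ act on each channel by real numbers $r_i^\pm$ and $r_i'^\pm$. By \eqref{chain}, $|r_i^\pm|\ge c_0\mu\lambda^{-3i/2}/i$. Put
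\[
G_i^\pm=\prod_{l=1}^i\frac{r_l^\pm}\mu,\qquad b_i=\lambda^{-3i(i+1)/4}\quad(i\ge1),
\]
and $G_0^\pm=1$, $b_i=1$ for $i\le0$. Then
\begin{equation}\label{G}
|G_i^\pm|\le b_i\le b_{i-1}\le C^i\,i!\,|G_i^\pm|,\qquad c_0\le|G_i^-/G_i^+|\le C .
\end{equation}
The last bound is trivial for the GOY model. For the SABRA model it is the reason for the signs in $\rho_d$. Since $\rho_{d+1}/\rho_d=(-1)^dd/(d+1)$, the number $\log|G_i^-/G_i^+|$ is an alternating sum of the terms of a bounded monotone sequence.

The attenuation of the ramp and the size of the signal are measured by
\[
\cG_m=\frac{\alpha_{m+1}}{\alpha_m}|G^+_{\ell+1}|,\qquad s_m=\cG_me^{-\mu t^*}.
\]
From \eqref{G},
\begin{equation}\label{logG}
\log\cG_m=-3(m+1)^6\log\lambda+O(m^3\log m).
\end{equation}

Given the background, \eqref{ramp} is linear. We write $\chi=\chi'+\chi''$, where $\chi'$ solves \eqref{ramp} without noise, with zero initial values, with $\chi'_0=\chi_0$ and with $\chi'_{\ell+1}=0$. Put
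\[
f_0=1_{\{t\le\tau\}}\frac{\alpha_{m+1}}{\alpha_m}R_{\ell+1}\chi'_\ell,\qquad
h(t)=\min\big\{e^{\mu(t-t^*)},e^{\mu(t-t^*)/5}\big\},
\]
and $t^\dagger=t^*+m^4/\mu$.

\begin{lemma}\label{l4}
For $t\le\tau$ and $1\le i\le\ell$,
\begin{equation}\label{crude}
|\chi_i'|\le Cb_ih,\qquad
|\chi_i''|\le C\frac{\alpha_m}{\alpha_{m+1}}\Big(\frac{k_{(i)}}{k_{n_m}}\Big)^K\big(\varsigma_mLe^{\mu t/10}+\bar X\big).
\end{equation}
As long as $\bar X\le1$,
\begin{equation}\label{f1}
|f-f_0|\le C\mu(\lambda^{-m^3}+\bar X^2)\bar X+C\mu\lambda^{-m^3}\varsigma_mLe^{\mu t/10}.
\end{equation}
Moreover,
\begin{equation}\label{f0}
\int_0^1e^{-\mu t}|f_0|\,dt\le e^{m^4}s_m,\qquad \int_{t^\dagger}^1e^{-\mu t}|f_0|\,dt\le e^{-m^4/2}s_m .
\end{equation}
\end{lemma}

\begin{proof}
We have $|\chi_0|\le Ch$ for $t\le\tau$. This follows from \eqref{F1} for the peak $m+1$ when $t<t^*$, and from \eqref{en} when $t\ge t^*$. By \eqref{R}, the function $y=\max_{1\le i\le\ell}|\chi_i'|/b_i$ satisfies
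\[
y(t)\le\frac\mu{20}\int_0^t(y+|\chi_0|)\,ds .
\]
Since $h(s)\le e^{-\mu(t-s)/5}h(t)$ for $s\le t$, Gronwall's lemma gives $y\le Ch$.

For $\chi''$, subtract $\varpi/\alpha_{m+1}$ and use the maximum norm with weights $k_{(i)}^{-K}$. By \eqref{R}, the coupling has norm at most $\mu/20$ in this norm. The sources are the noise and the value $\chi_{\ell+1}$, which is at most $|X|\alpha_m/\alpha_{m+1}$ in modulus. Gronwall's lemma gives the second bound in \eqref{crude}.

For $t\le\tau$ this bound yields \eqref{f1}, because $\|R_{\ell+1}\|\le C\mu\lambda^{-3p}$. For $t>\tau$ we have $\lambda^{-3p}\le\bar X^2$, and \eqref{en} gives $|f|\le C\mu\bar X^4$. Finally, \eqref{G} and \eqref{crude} give $|f_0|\le e^{Cm^3\log m}\cG_mh$, which implies \eqref{f0}.
\end{proof}

The total size of the input received by the peak $m$ is
\[
Q=\varsigma_mL^2+\int_0^1e^{-\mu t}|f_0|\,dt .
\]
The next lemma says that the peak fires unless its input nearly cancels.

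\begin{lemma}\label{l5}
(i) We have $\bar X(t)\le CQe^{\mu t}$ as long as $Qe^{\mu t}\le c_0$.

(ii) There is $\delta>0$ with the following property. Let $Z\neq0$ be in the range of $\Pi$, with $t_m\le1$, and let $t'\ge0$. Assume that
\begin{gather}
Q\le e^m|Z|,\qquad |Z|e^{\mu t'}\le e^{-m^3},\label{h1}\\
\Big|Z-g_m-\int_0^{t'}e^{-\mu t}\Pi f_0\,dt\Big|+\int_{t'}^1e^{-\mu t}|f_0|\,dt\le e^{-2m}|Z| .\label{h2}
\end{gather}
Then the peak $m$ fires with seed $Z$.
\end{lemma}

\begin{proof}
Let $X_{\rm lin}(t)=\int_0^te^{(t-s)\LL}(f_0\,ds+d\omega^m)$. By \eqref{semi} and an integration by parts in the noise term, $|X_{\rm lin}(t)|\le CQe^{\mu t}$. Lemma \ref{l3} and \eqref{f1} give, while $\bar X\le1$,
\begin{equation}\label{duh}
e^{-\mu t}|X(t)-X_{\rm lin}(t)|\le C\lambda^{-m^3}Q+C\mu\int_0^te^{-\mu s}(\lambda^{-m^3}+\bar X^2)\bar X\,ds .
\end{equation}
Let $Y(t)=\sup_{s\le t}e^{-\mu s}|X(s)|$, so that $\bar X\le e^{\mu t}Y$. Then
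\[
Y\le CQ+C\mu\lambda^{-m^3}Y+Ce^{2\mu t}Y^3,
\]
and (i) follows by continuity.

For (ii), put $t''=t_m-m^2/\mu$. By \eqref{h1}, $\mu(t_m-t')\ge m^3+\log\delta$. Hence $\Delta_m(t-t')\ge m^2$ for $t\ge t''-m^2/\mu$. For such $t$, \eqref{semi}, \eqref{h1} and \eqref{h2} give
\[
|e^{-\mu t}X_{\rm lin}(t)-Z|\le CQe^{-\Delta_m(t-t')}+Ce^{-2m}|Z|\le Ce^{-2m}|Z| .
\]
On $[0,t'']$ we have $Qe^{\mu t}\le e^{m-m^2}$, so (i) applies. This interval therefore contributes at most
\[
CQ(\mu\lambda^{-m^3}+e^{2m-2m^2})\le e^{-2m}|Z|
\]
to the right-hand side of \eqref{duh}. Thus $|X|\le\frac32E$ on $[t''-m^2/\mu,t'']$. Before this interval $|X|\le Ce^mE$. Together these bounds give $\bar X(t'')\le\frac32E(t'')$.

For $t''\le t\le t_m$, and as long as $\bar X\le2E$, \eqref{duh} now yields
\[
|X(t)-e^{\mu t}Z|\le CE(t)\big(e^{-2m}+E(t)^2\big).
\]
If $\delta$ is small, the bound $\bar X\le2E$ persists up to $t_m$, and \eqref{F2} follows. Inequality \eqref{F1} is clear on $[t'',t_m]$. For $t\le t''$ it follows from $|X|\le Ce^mE$, since $\Delta_m(t_m-t)/2\ge3m$.
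\end{proof}

The last ingredient is the resonance. It shows that the signal does not cancel itself, whatever happens beyond the peak $m+1$ after the time $t^*$. The proof is given in the Appendix.

\begin{lemma}\label{l6}
Let $m<M$ and $\varsigma_mL^2\le e^{m^5}s_m$. Then $Qe^{\mu t^\dagger}\le e^{-m^5}$, and
\[
\int_0^1e^{-\mu t}|f_0|\,dt\le Cms_m,\qquad
\Big|\int_0^{t^\dagger}e^{-\mu t}\Pi f_0\,dt-S_m\Big|\le Cs_m .
\]
Here $S_m$, like $s_m$, is a deterministic function of $Z_{m+1}$, and
\[
c_0ms_m\le|S_m|\le Cms_m .
\]
\end{lemma}

\section{Construction of random solutions}

Let $u^\nu$ be the solution of \eqref{SHELL} with initial condition \eqref{U}. Without noise it would be $e^{-\nu At}U$, which vanishes on the chain and converges to $U$. We therefore measure the error at the $m$-th scale by
\[
e_m(u)=\Big(\sum_{n\le n_m+2,\ 3\nmid n}|u_n|^2\Big)^{1/2}.
\]
Let $\tau_m^\nu$ be the first time at which $e_m(u^\nu)=\delta\alpha_m/2$, a fixed fraction of the height of the peak. We first determine this predictability time.

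\begin{theorem}\label{t1}
Consider the GOY or the SABRA model with $\lambda>1$ and \eqref{3D}. Let $H\in(0,1)$ and assume {\bf (N)}. Put $T_0=3\kappa^{-1}\log\lambda$. There are $\delta,C>0$ and $m_0$ such that, for every $m\ge m_0$,
\[
\lim_{\nu\to0}\PP\Big(\Big|\tau_m^\nu-\frac{T_0}m\Big|\le\frac C{m^2}\Big)=1 .
\]
\end{theorem}

\begin{proof}
We show by downward induction that, on an event of probability $1-o(1)$, all the peaks $m_0\le m\le M$ fire, and that $t_m\le C/m$.

(i) \emph{Comparison of noise and signal.} Let $\theta_m=1-\mu_m/\mu_{m+1}$ and
\[
D_m=3(m+1)^6\log\lambda-\gamma L\theta_m .
\]
If the peak $m+1$ fires, then $e^{-\mu_mt_{m+1}}=(|Z_{m+1}|/\delta)^{1-\theta_m}$. So for a forced peak $m<M$, \eqref{sig} and \eqref{logG} give
\begin{equation}\label{cmp}
\log\frac{\varsigma_m}{s_m}=D_m+(1-\theta_m)\log\frac{\varsigma_{m+1}}{|Z_{m+1}|}+O(m^4).
\end{equation}
We have $D_{m+1}-D_m\ge c_0m^5$. Let $m_*$ be the largest $m$ with $D_m\le m^{9/2}$. Then $c_0L^{1/7}\le m_*\le CL^{1/7}$, so that $m_*<M$. Also
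\begin{equation}\label{D}
D_m\le-c_0m_*^5\qquad\text{for }m<m_* .
\end{equation}

We work on the part of $\cA$ where the following two conditions hold. First, $|g_m|\ge\varsigma_mL^{-3}$ for all forced $m>m_*$. Second, if the peak $m=m_*$ is forced,
\begin{equation}\label{cross}
|g_m+S_m|\ge\max\{\varsigma_mL^{-3},\,m^{1/2}s_m\},
\end{equation}
where $S_m$ and $s_m$ are evaluated at $Z_{m+1}=g_{m+1}$. Since $g_{m+1}$ is independent of $g_m$, Lemma \ref{l2} shows that these conditions fail with probability at most $CM/L+Cm_*^{-1/2}$. This tends to zero.

\smallskip

(ii) \emph{Forced peaks with $m>m_*$.} We claim that they fire with seed $Z_m=g_m$. We first check that $s_m\le e^{-2m^4}\varsigma_m$. For $m=M$ this follows from \eqref{sig} and \eqref{logG}, because $s_M=\cG_M$ and $M^6\ge L^{6/5}$. For $m<M$ it follows from \eqref{cmp} and the induction hypothesis, because $D_m>m^{9/2}$ and $\log L=O(\log m)$.

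By \eqref{f0}, we then have $\int_0^1e^{-\mu t}|f_0|\,dt\le e^{-m^4}\varsigma_m$. So \eqref{h1} and \eqref{h2} hold with $Z=g_m$ and $t'=0$. Moreover $t_m\le CL/m^8\le C/m$. Lemma \ref{l5} proves the claim.

\smallskip

In the two remaining cases we take
\[
t'=t^\dagger,\qquad Z_m=g_m+\int_0^{t^\dagger}e^{-\mu t}\Pi f_0\,dt .
\]

(iii) \emph{The peak $m=m_*$, if it is forced.} By \eqref{cmp}, $\varsigma_mL^2\le e^{m^5}s_m$, so Lemma \ref{l6} applies. Together with \eqref{cross} it gives
\[
|Z_m|\ge\tfrac12\max\{\varsigma_mL^{-3},m^{1/2}s_m\},\qquad Q\le\varsigma_mL^2+Cms_m .
\]
Hence $Q\le CL^5|Z_m|\le e^m|Z_m|$. Also $|Z_m|e^{\mu t^\dagger}\le CQe^{\mu t^\dagger}\le e^{-m^3}$. Thus \eqref{h1} holds, and \eqref{h2} follows from \eqref{f0}. Again $t_m\le CL/m^8\le C/m$, and the peak fires.

\smallskip

(iv) \emph{Peaks with $m<m_1:=\max\{j,m_*\}$.} We claim that $\varsigma_mL^2\le s_m$. This is trivial if $m<j$. Otherwise it follows from \eqref{cmp} and \eqref{D}, provided that $|Z_{m+1}|\ge\varsigma_{m+1}L^{-4}$. That bound holds by (iii) if $m+1=m_*$, and by \eqref{Z} below at the later steps.

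Lemma \ref{l6} now gives $Z_m=S_m+O(s_m)$, so that
\begin{equation}\label{Z}
c_0ms_m\le|Z_m|\le Cms_m,\qquad Q\le Cms_m .
\end{equation}
Conditions \eqref{h1} and \eqref{h2} follow as in (iii). By \eqref{Z} and \eqref{logG},
\[
t_m=t_{m+1}+\frac{\log(1/\cG_m)+O(\log m)}{\mu_m}=t_{m+1}+\frac{T_0}{m^2}+O(m^{-3}).
\]
Since $t_{m_1}\le C/m_1$, summation gives
\begin{equation}\label{tm}
t_m=\frac{T_0}m+O(m^{-2})+O(1/m_1).
\end{equation}
The constants do not depend on $m_0$. So $t_m\le1/2$ if $m_0$ is large, the peak fires, and the induction is complete.

\smallskip

(v) Recall that $e_m(u^\nu)=\alpha_m|X^m|$. By \eqref{F1} and \eqref{F2}, $t_m-C/\mu_m\le\tau_m^\nu\le t_m$. For fixed $m$ we have $m_1\ge m^2$ when $\nu$ is small, and \eqref{tm} finishes the proof.
\end{proof}

We now come to the main theorem.

\begin{theorem}\label{t2}
Under the assumptions of Theorem \ref{t1}, the model is spontaneously stochastic at $U$. More precisely:

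(i) Every limit law is carried by solutions of the deterministic inviscid equation \eqref{euler} with $u(0)=U$. For every $t\in(0,1]$, its restriction to $[0,t]$ gives mass zero to the steady solution $U$, and mass at most $1/2$ to any single path. For the GOY model this restriction has no atoms.

(ii) If $u^\nu$ and $\tilde u^\nu$ start from $U$ and are driven by independent copies of the noise, then for all sufficiently large $m$
\[
\liminf_{\nu\to0}\PP\Big(\sup_{t\le2T_0/m}\|u^\nu(t)-\tilde u^\nu(t)\|\ge\frac{\delta\alpha_m}2\Big)\ge\frac12 .
\]
\end{theorem}

\begin{proof}
Let $\mathbf P$ be a limit law. The first assertion is Proposition \ref{p1}. The set of paths with $\sup_{t\le2T_0/m}e_m(u(t))\ge\delta\alpha_m/2$ is closed. By Theorem \ref{t1} it has $\mathbf P$-measure one for all large $m$. Hence, $\mathbf P$-almost surely, the chain does not vanish identically on any interval $[0,t]$.

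The map $\cS$ preserves the equation, the initial condition and the law of the noise. So it preserves the law of $u^\nu$, and therefore $\mathbf P$. A path on $[0,t]$ which is fixed by $\cS$ has mass zero, by what we have just shown. Any other path has the same mass as its image under $\cS$, hence mass at most $1/2$.

The GOY model is also invariant under multiplication of all $u_{3i+1}$ by $e^{\mathrm i\vartheta}$ and of all $u_{3i+2}$ by $e^{-\mathrm i\vartheta}$. These rotations preserve $U$ and the law of the noise. A path whose chain is not zero has an infinite orbit under them, so it has mass zero.

For (ii), we have $\|\tilde u^\nu-\cS\tilde u^\nu\|\ge2e_m(\tilde u^\nu)$. With probability $1-o(1)$, one of $\|u^\nu-\tilde u^\nu\|$ and $\|u^\nu-\cS\tilde u^\nu\|$ therefore reaches $\delta\alpha_m/2$ by the time $2T_0/m$. These two processes have the same law.
\end{proof}

In particular, solutions of \eqref{euler} are not unique for an initial condition which lies in $V_\alpha$ for all $\alpha<1/2$. By Proposition \ref{p1}, Theorem \ref{t2} cannot hold for any initial condition in $V_{1/2}$.

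\section{An example: the standard parameters}

Take $\lambda=2$, $a=1$ and $b=c=-1/2$, the usual values in simulations. The polynomial \eqref{char} is $z^4-\frac38z^2-\frac18$, so that
\[
\kappa=\tfrac14\sqrt{3+\sqrt{41}}+O(\eta),\qquad T_0=\frac{12\log2}{\sqrt{3+\sqrt{41}}}+O(\eta).
\]
Let the $\zeta_n$ be Brownian motions, and take $\sigma_n=\nu^\gamma$ on all shells with $k_n\le\nu^{-1/4}$. Assumption {\bf (N)} holds for every $\gamma>1/4$, however large. The error reaches the $m$-th peak at time $T_0/m+O(m^{-2})$, and the limit is random. Both conclusions remain true, with the same $U$ and the same $T_0$, if the Brownian motions are replaced by fractional ones. They also remain true if the noise is removed from all shells up to the last peak $n_j\le N-2$.

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{l6}]
Write $\Delta=\Delta_{m+1}=\mu_{m+1}-\mu$, and recall that $\mu/\Delta$ is comparable to $m$.

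\smallskip

(i) \emph{The deep part of the background is almost frozen.} By \eqref{f0}, the hypothesis and \eqref{logG},
\[
Qe^{\mu t^\dagger}\le2e^{m^5+m^4}\cG_m\le e^{-c_0m^6}.
\]
This proves the first assertion. By Lemma \ref{l5} (i), $\bar X\le e^{-c_0m^6}$ on $[0,t^\dagger]$, so $t^\dagger\le\tau$. By \eqref{crude}, $\chi''$ is also at most $e^{-c_0m^6}$ on this interval, and so are $\chi_{\ell+1}$ and $\chi_{\ell+2}$. As in Lemma \ref{l4}, $|\chi_0|+|\chi_{-1}|\le Ch$.

The background shells which enter $R_i$ and $R_i'$ are driven by products of values $\chi_l$ with $l\ge i-3$. We integrate their equations, using \eqref{small}, \eqref{crude} and $\mu\int_0^th^2ds\le Ch(t)^2$. This shows that they differ from $U$ by at most
\[
C\alpha_{m+1}\big(e^{-c_0m^4}+b_{i-3}^2h^2\big).
\]
Hence, in each channel (we omit the sign $\pm$), on $[0,t^\dagger]$,
\begin{gather}
\dot\chi_i'=r_i\chi_{i-1}'+r_i'\chi_{i+1}'+N_i\quad(1\le i\le\ell),\label{fro}\\
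f_0=\frac{\alpha_{m+1}}{\alpha_m}\big(r_{\ell+1}\chi_\ell'+N_{\ell+1}\big),\label{fro2}
\end{gather}
where the errors, which include the viscous term and all coupling between the channels, satisfy
\[
|N_i|\le C\mu\big(e^{-c_0m^4}+b_{i-3}^2h^2\big)\,b_{i-1}h .
\]

We have
\[
\mu\int_0^1e^{-\mu(t-t^*)}h^3dt\le C,\qquad \mu\int_0^1e^{-\mu(t-t^*)}h\,dt\le Cm^8 .
\]
Put $\chi'_{\ell+1}=0$ as before, and
\[
\varepsilon_i=\frac1{|G_i|}\Big(\int_0^{t^\dagger}e^{-\mu(t-t^*)}|N_i|\,dt+e^{-\mu(t^\dagger-t^*)}|\chi_i'(t^\dagger)|\Big).
\]
By \eqref{G} and \eqref{crude},
\[
\varepsilon_i\le C^i\,i!\,\big(b_{i-3}^2+m^8e^{-c_0m^4}\big).
\]
The numbers $b_i$ decay like $\lambda^{-3i^2/4}$, and $C^\ell\ell!\le e^{Cm^3\log m}$. Therefore
\begin{equation}\label{eps}
\sum_{i=1}^{\ell+1}\varepsilon_i\le C .
\end{equation}

\smallskip

(ii) \emph{Transfer along the ramp.} Put
\[
y_i=\frac\mu{G_i}\int_0^{t^\dagger}e^{-\mu(t-t^*)}\chi_i'\,dt,\qquad
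\tilde y_i=\frac\mu{|G_i|}\int_0^{t^\dagger}e^{-\mu(t-t^*)}|\chi_i'|\,dt,
\]
and $q_i=r_i'r_{i+1}/\mu^2$. By \eqref{R}, $\sum|q_i|\le1/10$. Multiply \eqref{fro} by $e^{-\mu(t-t^*)}/G_i$ and integrate by parts. Do the same with the differential inequality for $|\chi_i'|$. For $1\le i\le\ell$ this gives
\[
|y_i-y_{i-1}-q_iy_{i+1}|\le\varepsilon_i,\qquad
\tilde y_i\le\tilde y_{i-1}+|q_i|\tilde y_{i+1}+\varepsilon_i,
\]
with $y_{\ell+1}=\tilde y_{\ell+1}=0$. After summation in $i$, the terms containing $q_i$ define an operator of norm at most $1/10$ for the maximum norm. By \eqref{eps} we obtain
\begin{equation}\label{T}
y_\ell=T\,y_0+O(1),\qquad \tilde y_\ell\le C\tilde y_0+C .
\end{equation}
Here $T=T^\pm$ is the value of $y_\ell$ in the homogeneous recursion with $y_0=1$. It is deterministic, and $|T-1|\le1/9$.

\smallskip

(iii) \emph{The resonance.} Let $\phi$ be the coordinate of $Z_{m+1}/|Z_{m+1}|$ at site $0$. It lies in the dominant channels, and $|\phi|\ge c_0$ by Lemma \ref{l1} and the choice of $d_0$. Put $t^-=t^*-(m+1)^2/\mu_{m+1}$, so that $\Delta(t^*-t^-)\ge7m$. We split the integral defining $y_0$ into three parts.

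On $[0,t^-]$, \eqref{F1} bounds the integrand by $e^{\Delta(t-t^*)/2}$. This part contributes $O(me^{-3m})$.

On $[t^*,t^\dagger]$ we know only that $|\chi_0|\le C$. This part contributes $O(1)$.

On $[t^-,t^*]$, \eqref{F2} gives
\[
e^{-\mu(t-t^*)}\chi_0(t)=\delta\phi\,e^{\Delta(t-t^*)}+O\big(e^{\mu(t-t^*)}+e^{-m}e^{\Delta(t-t^*)}\big).
\]
Adding the three parts,
\begin{equation}\label{y0}
y_0^\pm=\frac{\delta\mu}\Delta\,\phi^\pm+O(1),\qquad \tilde y_0^\pm\le Cm .
\end{equation}

\smallskip

(iv) \emph{Conclusion.} By \eqref{fro2}, \eqref{eps}, \eqref{T} and \eqref{y0}, in each channel
\[
\int_0^{t^\dagger}e^{-\mu t}f_0^\pm\,dt=s_m\frac{G_{\ell+1}^\pm}{|G_{\ell+1}^+|}\Big(\frac{\delta\mu}\Delta\,T^\pm\phi^\pm+O(1)\Big).
\]
In the same way, using the last bound in \eqref{G}, $\int_0^{t^\dagger}e^{-\mu t}|f_0|\,dt\le Cms_m$. The rest of this integral is covered by \eqref{f0}.

Let $S_m$ be the image under $\Pi$ of the vector supported at the shell $n_m+2$ whose two components are the main terms above. It is a deterministic function of $Z_{m+1}$. By Lemma \ref{l1} and \eqref{G}, its norm is comparable to $s_m\mu/\Delta$, and hence to $ms_m$.
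\end{proof}

\end{document}
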